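# Exact Fully Dynamic Minimum Cut in Subpolynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We maintain an exact minimum cut of an unweighted multigraph under edge insertions and deletions in $n^{o(1)}$ amortized time per update, for every value of the edge connectivity. The algorithm is Monte Carlo and works against an adaptive adversary. The best previous bound in terms of $n$ was $\tilde O(n^{12/13})$, for simple graphs. As a consequence, the maximal $k$-edge-connected subgraphs of an unweighted graph can be computed in almost-linear time for every $k$.

## 1. Introduction

Let $G$ be an undirected, unweighted multigraph on $V=\{1,\dots,n\}$ with edge connectivity $\lambda$. The problem of maintaining $\lambda$ exactly, with no bound on its value, goes back to Thorup [Tho07]. The best known times per operation are as follows.

| Source | Scope | Time |
|---|---|---|
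| Thorup [Tho07] | polylogarithmic $\lambda$ | $\tilde O(\sqrt n)$ |
| Jin, Sun, Thorup [JST24] | $\lambda\le(\log n)^{o(1)}$ | $n^{o(1)}$ |
| El-Hayek, Henzinger, Li [EHL26] | $\lambda\le 2^{O(\log^{3/4-\varepsilon}n)}$ | $n^{o(1)}$ amortized |
| Goranci et al. [G+23] | simple graphs | $\tilde O(n)$ |
| de Vos, Christiansen [dVC25] | simple graphs with $m$ edges | $\tilde O(m^{11/12})$ amortized |
| Kenneth-Mordoch, Krauthgamer [KK26] | simple graphs | $\tilde O(n^{12/13})$ |
| Kenneth-Mordoch, Krauthgamer [KK26] | multigraphs | $\tilde O(n^{3/2})$ |

For unrestricted $\lambda$, subpolynomial time was known only for approximation, with ratio $1+o(1)$ [EHL25]. We obtain it for the exact problem.

Order the edges by smaller endpoint, then larger endpoint, then insertion time. For distinct edge sets write $A\prec B$ if $|A|<|B|$, or if $|A|=|B|$ and the first edge of $A\triangle B$ lies in $A$. The **canonical minimum cut** of a connected graph is the cut whose edge set is $\prec$-least. For a disconnected graph it is the component of vertex 1. This bipartition depends only on the current graph.

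**Theorem 1.** Let $m\le \mathrm{poly}(n)$ be the number of initial edges plus the number of updates. A randomized algorithm maintains $\lambda$ and the canonical minimum cut in total time $(n+m)\,n^{o(1)}$. At any time it can

- return $\lambda$ in $O(1)$ time;
- decide whether the cut separates two given vertices in polylogarithmic time;
- list the edges of the cut in $(\lambda+1)\,n^{o(1)}$ time.

The answers and time bounds hold with high probability, even against an adversary that chooses updates after seeing all previous answers.

**Theorem 2.** Let $G$ be an unweighted multigraph with $m$ edges. For any $k$, its maximal $k$-edge-connected subgraphs can be computed in $O(n)+m^{1+o(1)}$ time, with probability $1-1/\mathrm{poly}(m)$. The same bound holds for computing the exact strength of every edge.

The strength of an edge is the largest $k$ such that it lies in a $k$-edge-connected subgraph. Almost-linear time for the subgraph problem was known only for subpolynomial $k$; see [SY23]. For general $k$ the known bounds were $\tilde O(m+k^3n^{3/2})$ [F+20], $\tilde O(m+n^2/k)$ for simple graphs [HKMR25], and $\tilde O(m\min\{m^{3/4},n^{4/5}\})$, which also allows weights [NS23].

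Our dynamic bound is amortized, whereas the bounds of [KK26] in the table are worst-case. The restriction to unweighted updates is necessary under the OMv conjecture, by a lower bound of Nanongkai and Saranurak (see [GHT18]).

**Approach.** We use the idea of Kenneth-Mordoch [K26]: carry a lexicographic tie-breaking rule through Karger's search for cuts that cross a tree at most twice [Kar00]. The output is then canonical and reveals nothing about the algorithm's random choices. We break ties on edges rather than vertices, which makes the rule additive and compatible with submodularity. This lets us report cuts while keeping the same random samples throughout. Theorem 2 depends on it, because there each reported cut determines the next updates.

The speed comes from two new structures. Suppose $\lambda\approx k$. Section 3 gives a tree that changes only $n^{o(1)}/k$ times per update, and whose usable edges are each crossed by only $k\,n^{o(1)}$ graph edges. Sections 4 and 5 maintain the best cut crossing such a tree at most twice, in $n^{o(1)}$ time per graph update and $k\,n^{o(1)}$ time per tree change.

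## 2. Tools

Write $\delta_G(S)$ for the set of edges leaving $S$. "With high probability" (w.h.p.) means probability at least $1-n^{-c}$ for any desired constant $c$. All update sequences have polynomial length, so we may take union bounds over time. We use the following results.

1. **Connectivity** [HLT01]. Connected components and minimum spanning forests can be maintained deterministically in $\tilde O(1)$ amortized time.
2. **Cuts of size two** [JST24, Theorem 1.1]. A deterministic algorithm with $n^{o(1)}$ update time outputs a minimum cut whenever the edge connectivity is at most 2. To allow parallel edges, cap multiplicities at 3, replace each vertex by a $K_4$, and let the $i$th parallel edge join the $i$th copies of its ends.
3. **Dynamic trees** [HK99, AHLT05]. Euler-tour trees and top trees support in $\tilde O(1)$ time links, cuts, counting and selecting marked edges on a path, counting and selecting marked vertices on a side of an edge, and finding a weighted centroid. Top trees also maintain any constant-size cluster summary that can be combined in constant time.
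4. **Sampling** [Kar99]. If edges are kept independently with probability $q\ge\min\{1,c_0\log n/\lambda\}$, for a large constant $c_0$, then w.h.p. every cut has between $0.9$ and $1.1$ times its expected size.

## 3. A low-congestion tree that respects all 2-edge cuts

**Proposition 3.** Let $K$ be a dynamic multigraph on $V$ that is always connected. We can deterministically and explicitly maintain a tree $T$ on $V$, with each edge labelled *soft* or *rigid*, such that:

- **(a)** The soft edges form a subset of $E(K)$. No rigid edge crosses a cut $S$ with $|\delta_K(S)|\le2$.
- **(b)** The fundamental cut of each soft edge contains at most $\alpha=2^{O(\sqrt{\log n})}$ edges of $K$.

The total time, and hence the total number of changes to $T$, is $n^{o(1)}$ times the sum of the initial size of $K$ and the number of updates.

Rigid edges need not be edges of $K$. The proof combines the classical cactus of 2-edge cuts [Din92], terminal-splitting arguments as in [C+21], and multilevel rebuilding as in [JS21].

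### 3.1 The cactus under deletions

Let $D$ be a multigraph undergoing edge deletions and additions of isolated vertices. We partition its vertices into *parts*. Each edge of $D$ is either *loose* or belongs to exactly one *ring*. A ring is a closed walk that alternates between edges of $D$ and *virtual edges*. A virtual edge has both ends in one part and may be a loop. The *torso* of a part is the graph of virtual edges on that part.

Define a graph $\Phi$ whose nodes are the vertices of $D$ and the rings. Its edges are:

- a path through the vertices of each part, with capacities $\infty$;
- the loose edges, with capacity 1;
- for each virtual edge, an edge of capacity 2 from its ring to one of its ends.

We maintain two invariants: $\Phi$ is a forest, and every torso is 3-edge-connected.

Let $F$ consist of the part paths, labelled rigid, together with the loose edges and all but one of the $D$-edges of each ring, labelled soft. With parts contracted, $F$ replaces the star of each ring in $\Phi$ by a path. Hence $F$ is a forest.

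**Lemma 4.** If $D$ has initial size $N$, these objects can be maintained in total time $N\,n^{o(1)}$, plus $\tilde O(1)$ per added vertex. Moreover:

1. A set $S$ with $|\delta_D(S)|\le2$ splits no part. In particular, $D$, $\Phi$ and $F$ have the same components on the vertices.
2. If $S$ is a union of parts, then $|\delta_D(S)|\le2|\delta_F(S)|$.
3. If an edge of $\Phi$ of finite capacity $c$ has vertices on both sides, exactly $c$ edges of $D$ join the two sides.

*Proof.* Initially the parts are the 2-edge-connected components and the bridges are loose. Every other edge forms a ring with one parallel virtual edge. Then $\Phi$ is a forest and all torsos are 2-edge-connected.

*Repair.* Suppose the torso of $Y$ has a cut $(A,B)$ with two edges $ab,a'b'$, where $a,a'\in A$. Their rings $\Gamma,\Gamma'$ differ because $\Phi$ is a forest. Split $Y$ into $A$ and $B$, and replace these two virtual edges by $aa'$ and $bb'$. This merges the rings into one ring $\Gamma''$.

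Both new torsos are 2-edge-connected, since each of their cuts has the size of a cut of the old torso. With parts contracted, the path $\Gamma,Y,\Gamma'$ of $\Phi$ becomes $A,\Gamma'',B$. Contracting either path gives the same graph, so $\Phi$ remains a forest. Repeat until all torsos are 3-edge-connected.

*Deletion.* A loose edge is simply removed. When a ring edge is deleted, dissolve the ring: remove its virtual edges and make its other $D$-edges loose. A star becomes a path, so $\Phi$ remains a forest. Each torso loses at most one edge and stays 2-edge-connected. Now repair.

*Time.* To find torso cuts, apply Tool 2 to the union of the torsos plus a hub joined by three edges to one vertex of each part. A 2-edge cut of this graph is a 2-edge cut of one torso. There are at most $N$ splits, so there are $O(N)$ torso updates. When splitting a part, move the smaller side, found with Tool 1. When merging rings, move the smaller ring. A loose edge never rejoins a ring. Thus $\Phi$ and $F$ change $O(N\log N)$ times.

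*Properties.* Suppose $S$ splits a part. Contract the parts in $\Phi$, and keep only the edges that represent virtual edges crossing $S$. In this nonempty forest each non-isolated part has degree at least 3, so at least three rings are leaves. A closed walk crosses $S$ an even number of times. Hence each of these rings has a $D$-edge crossing $S$, which proves (1).

If $S$ is a union of parts, each ring has an even number of $D$-edges crossing $S$. This proves (2). In (3), the joining edges are the loose edge itself, or the two ring edges next to the virtual edge in question. ∎

### 3.2 Centers

Consider a fully dynamic graph during one *phase*. At the start, $D$ is the whole graph. An inserted edge is not added to $D$. It is called *outer*, and it places one *token* on each endpoint. We may also *expel* an edge: delete it from $D$ and make it outer, again placing two tokens. Tokens remain until the phase ends, even if their edge is deleted.

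Write $t(U)$ for the number of tokens on $U$. Call the components of $D$ *blobs*.

**Lemma 5.** By expelling at most $60j$ edges during the first $j$ updates, for every $j$, we can maintain in each blob a vertex $z$, its *center*, such that
$$t(U)\le|\delta_D(U)| \tag{1}$$
for every union of parts $U$ in that blob with $z\notin U$. The time per phase is $n^{o(1)}$ times the sum of the initial size and the number of updates.

*Proof.* It suffices to ensure:

> (∗) Each edge of $\Phi$ in the blob of finite capacity $c$ has at most $c$ tokens on the side away from $z$.

Indeed, removing the part of $z$ from its tree in $\Phi$ leaves branches with at most two tokens each. No edge of $D$ joins different branches, so we may assume that $U$ is nonempty and lies in one branch. If $|\delta_D(U)|\ge2$, then (1) holds. Otherwise $\delta_D(U)$ is a single edge, which is loose by parity. Then $U$ is its far side and has at most one token.

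Apply the following rules to every changed blob. Let $d$ be its number of tokens. If $d=0$, any vertex is a center.

**Rule 1.** If an edge of $\Phi$ of capacity $c$ has more than $c$ tokens on each side, expel the $c$ edges given by Lemma 4(3).

If Rule 1 does not apply, find a token-weighted centroid of the blob's tree. Each component left by removing it, called a *direction*, has at most $d/2$ tokens. If some centroid is a vertex, that vertex satisfies (∗).

Otherwise the centroid is a ring. Each direction has at most two tokens, because Rule 1 fails. Each also has fewer than $d/2$ tokens, since with exactly $d/2$ the adjacent vertex would be a centroid. So $d\ge3$. If $d=3$, let $z$ be the ring's neighbor in a direction with one token. Only one edge changes its far side. That edge has capacity 2 and now has two tokens beyond it, so (∗) holds.

**Rule 2.** In the remaining case $d\ge4$, walk around the ring. Expel the $D$-edge following each virtual edge whose direction has a token.

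To count expulsions, give each blob the potential
$$\psi(d)=0\ \ (d\le3),\qquad \psi(4)=4,\qquad \psi(d)=30d-135\ \ (d\ge5).$$
This function is convex with $\psi(0)=0$, so splitting a blob without adding tokens does not raise the total. An insertion raises it by at most 60. Each rule lowers it by at least the number of expelled edges:

- For Rule 1 with $c=2$ and sides holding $a,b\ge3$ tokens, $\psi(a+b)-\psi(a+2)-\psi(b+2)=15$.
- For Rule 1 with $c=1$, the drop is at least 15 if $a,b\ge3$. If $a=2$, it is at least $\psi(b+2)-\psi(b+1)\ge4$.
- Under Rule 2, a direction with $a\in\{1,2\}$ tokens accounts for one expelled edge and one piece with $a+2$ tokens. If $d=4$, every such $a$ is 1, so the cost is $4=\psi(4)$. If $d\ge5$, the cost is $\sum(1+\psi(a+2))\le2.5d\le\psi(d)$.

To detect Rule 1, keep $\Phi$ in a top tree. Each cluster stores its token count capped at 3. For each choice of capped token counts beyond its at most two boundary nodes, it also stores an edge to which the rule would apply, if there is one. These summaries combine in constant time.

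At a ring centroid with $d\le4$, we inspect the tokens individually to decide which case holds. The walk in Rule 2 is paid for by the dissolution of the ring. ∎

### 3.3 Proof of Proposition 3

**The hierarchy.** We maintain graphs $K_0=K,K_1,\dots,K_L$, where $K_L$ has one vertex. Level $\ell$ runs Lemma 5 on $K_\ell$, with associated graphs $D_\ell$ and $F_\ell$. The graph $K_{\ell+1}$ is obtained by contracting the blobs and dropping loops. Thus vertices of $K_\ell$ are subsets of $V$, and edges of $K_{\ell+1}$ are outer edges of level $\ell$.

When a blob splits, the piece with more vertices of $K_\ell$ keeps its name. The other piece becomes a new vertex of $K_{\ell+1}$, and its outer edges are moved by deletion and reinsertion. Each end of an outer edge is renamed $O(\log n)$ times in a phase. By Lemma 5, $j$ updates in a phase of level $\ell$ therefore cause $O(j\log n)$ updates at level $\ell+1$.

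Let $\kappa=2^{\lceil\sqrt{\log n}\rceil}$, and let $N_\ell$ be the number of edges of $K_\ell$ at the start of its phase. An update of $K$ is processed level by level, each level receiving one batch. If the batch brings the number of updates in the phase above $N_\ell/\kappa$, start a new phase with the updated $K_\ell$. This graph is connected, so $K_{\ell+1}$ becomes a single vertex and higher levels are discarded.

We have $N_{\ell+1}\le61N_\ell/\kappa$, so $L=O(\sqrt{\log n})$. Level $\ell$ receives $O(\log n)^\ell=n^{o(1)}$ updates per update of $K$, amortized. A phase triggered by $j$ updates starts with at most $(\kappa+1)j$ edges. The total time is therefore as claimed.

**The tree.** Give each vertex of each $K_\ell$ a *representative* in $V$. A vertex of $K_0$ represents itself, and a blob has the representative of its center.

For each soft edge of each $F_\ell$, put the corresponding original edge of $K$ in $T$. For each rigid edge of $F_\ell$, put in $T$ a rigid edge between the representatives of its ends. By induction, the edges from levels below $\ell$ form a spanning tree on each vertex of $K_\ell$. So $T$ is a tree. A change of center changes at most $L$ representatives, and hence $O(L)$ rigid edges.

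Fix $S\subseteq V$. Let $S_\ell$ be the set of vertices of $K_\ell$ whose representative lies in $S$. Let $U_\ell$ be the set of vertices that $S_\ell$ separates from the center of their blob. If $S_\ell$ is a union of parts, summing (1) over blobs gives
$$t(U_\ell)\le|\delta_{D_\ell}(S_\ell)|. \tag{2}$$

**Proof of (a).** Suppose $|\delta_{K_\ell}(S_\ell)|\le2$, as holds for $\ell=0$. By Lemma 4(1), $S_\ell$ is a union of parts, so no rigid edge from level $\ell$ crosses $S$. An edge of $K_{\ell+1}$ crossing $S_{\ell+1}$ is outer, and either crosses $S_\ell$ or has a token in $U_\ell$. By (2), there are at most $|\delta_{K_\ell}(S_\ell)|\le2$ such edges. Induction proves (a).

**Proof of (b).** Let $S$ be a side of a soft edge of $T$. No rigid edge crosses $S$, so every $S_\ell$ is a union of parts. Call an end of an edge of $K_\ell$ *wrong* if $S$ separates its original endpoint from the representative of its endpoint in $K_\ell$. Let $W_\ell$ count the wrong ends, so $W_0=0$.

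Only one edge of $T$ crosses $S$, so $|\delta_{F_\ell}(S_\ell)|\le1+W_\ell$. Lemma 4(2) and (2) give
$$t(U_\ell)\le|\delta_{D_\ell}(S_\ell)|\le2(1+W_\ell).$$
Also $W_{\ell+1}\le W_\ell+t(U_\ell)$. Hence $1+W_\ell\le3^\ell$.

Consider an edge of $\delta_K(S)$ at the last level $\ell$ containing it. Its ends lie in one blob. It has a wrong end, or lies in $\delta_{D_\ell}(S_\ell)$, or is outer with a token in $U_\ell$. There are at most $5\cdot3^\ell$ such edges. Summing gives $|\delta_K(S)|\le3^{L+1}$. ∎

## 4. The minimum of a changing Monge matrix

A matrix $M$ is *Monge* if $M_{ij}+M_{i'j'}\le M_{ij'}+M_{i'j}$ whenever $i<i'$ and $j<j'$. In any interval of columns, the position of the leftmost row minimum is then nondecreasing in the row index.

A *line* is a gap between consecutive rows or columns. A *rectangle* is a row interval times a column interval. An *oracle* returns the position of a minimum in a rectangle.

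**Lemma 6.** Let $M$ have at most $n$ rows and columns and be Monge at all times. Suppose that:

- two current entries can be compared in $\tilde O(1)$ time;
- $s_0$ lines are announced initially;
- each update announces $O(1)$ lines, and adds a constant to each cell of the grid formed by those lines;
- an $\tilde O(1)$-time base oracle handles every rectangle crossed by no line announced so far.

Then the position of a minimum of $M$ can be maintained with $\tilde O(s_0+1)$ preprocessing time and $n^{o(1)}$ amortized update time.

*Proof.* We first give a static construction, adapting the envelope trees of [KMNS12].

Partition the columns into $s$ consecutive blocks. Let $\mathcal I$ be a family of row intervals that contains all single rows and is closed under taking subintervals. Suppose an oracle handles $I\times J$ when $I\in\mathcal I$ and $J$ lies in one block. We extend it to all column intervals $J$.

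Build a balanced binary tree on the blocks. For each node $v$, partition the rows into intervals called *pieces*. Label each piece with a block that contains, for each row of the piece, that row's leftmost minimum among the columns of $v$. By monotonicity, the left child of $v$ wins on a prefix of the rows. Find this prefix by binary search, using the children's pieces and $O(\log n)$ oracle calls. The number of pieces of $v$ is at most its number of blocks.

For each piece that belongs to $\mathcal I$, store the position of the minimum in that piece times its block. Build a range-minimum tree on these positions. The whole construction uses $\tilde O(s)$ calls and comparisons.

To answer $I\times J$, split $J$ into two partial blocks and $O(\log n)$ tree nodes. Each partial block needs one call. At a tree node, the at most two pieces partly overlapping $I$ need one call each. The pieces inside $I$ belong to $\mathcal I$, so the range-minimum tree handles them.

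Now suppose we have $s$ lines and an oracle for rectangles within one cell of their grid. Apply the construction with $\mathcal I$ the intervals inside one row block. Then apply it to the transpose, with $\mathcal I$ all column intervals. The result handles every rectangle using $O(\log^2n)$ calls and $\tilde O(1)$ other time.

The construction stores only positions. A query for a rectangle $R$ calls the given oracle only on subrectangles of $R$, and relies only on stored facts about the order of entries inside $R$. Consequently:

> (†) The answer for $R$ remains correct after $M$ changes, provided all entries of $R$ changed by the same amount and the given oracle answers its calls correctly.

For the dynamic structure, let $B=2^{\lceil\sqrt{\log n}\rceil}$, and choose $h=O(\sqrt{\log n})$ so that $B^h$ exceeds the number of updates. After $t$ updates, let $t_j$ be the largest multiple of $B^{h-j}$ that is at most $t$. Thus $t_0=0$ and $t_h=t$.

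Build an oracle $\mathcal O_0$ from the base oracle and the initial lines. Whenever $t_j$ changes, rebuild $\mathcal O_j$ from $\mathcal O_{j-1}$ and the lines announced in $(t_{j-1},t_j]$. By (†) and induction, $\mathcal O_j$ is correct on every rectangle crossed by no line announced after $t_j$. In particular, $\mathcal O_h$ handles the whole matrix.

Any query takes $(\log n)^{O(h)}$ time. The oracle $\mathcal O_j$ is rebuilt once per $B^{h-j}$ updates, from $O(B^{h-j+1})$ lines. The amortized time is $B(\log n)^{O(h)}=n^{o(1)}$. ∎

## 5. The best cut crossing at most two soft edges

Let $T$ be a tree on $V$ with soft and rigid edges. Call the edges of $G$ *chords*. The *route* of a chord is the sequence of soft edges on the tree path between its ends.

For a soft edge $e$, let $C(e)$ be the set of chords whose route contains $e$, and let $x_e$ be its indicator vector. Add a symbol $\bot$ with $C(\bot)=\emptyset$.

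A *candidate* is a pair $\{e,f\}$, where $e$ is soft and $f$ is another soft edge or $\bot$. Its edge set $C(e)\triangle C(f)$ is a cut of $G$ with both sides nonempty. Given $k\ge1$, the candidate is *relevant* if $f=\bot$ or $|C(e)\cap C(f)|\ge k/2$.

**Proposition 7.** Consider a sequence, fixed in advance, of edge updates to $G$ and batches of changes to $T$. Let $m$ count the initial chords and chord updates, and let $r$ count the tree edges changed. Suppose that always $|C(e)|\le\Lambda$ for every soft $e$, where $k\le\Lambda\le k\,n^{o(1)}$.

W.h.p., in total time $(m+k(n+r))\,n^{o(1)}$, we can maintain a candidate whose cut is $\preceq$ the cut of every relevant candidate, whenever $T$ has a soft edge.

For the analysis, assign the chords distinct positive, polynomially bounded integer labels that respect the edge order. Put
$$w(p)=1-2^{-\mathrm{label}(p)-1},\qquad \mathrm{val}(e,f)=w\bigl(C(e)\triangle C(f)\bigr).$$
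Then $A\prec B$ if and only if $w(A)<w(B)$. The algorithm never computes these weights.

### 5.1 Listing a cut

We use the XOR technique of [KKM13]. In each of $O(\log n)$ repetitions, assign each chord to one of $2\Lambda$ random buckets. For each vertex and bucket, store the XOR of the labels of the incident chords. Aggregate these values in an Euler-tour tree of $T$. A chord update costs $\tilde O(1)$, and a link or cut costs $\tilde O(\Lambda)$.

Summing over one side of $e$ cancels all chords outside $C(e)$. W.h.p. each chord of $C(e)$ is alone in its bucket in some repetition. We test the content of every bucket for being a chord of $C(e)$. This lists $C(e)$ in $\tilde O(\Lambda)$ time.

### 5.2 Segments

Choose $V=V_0\supseteq V_1\supseteq\cdots$ by keeping each vertex independently with probability $1/2$ at each step. W.h.p. only $O(\log n)$ of these sets are nonempty.

Let $T_\ell$ be the minimal subtree of $T$ containing $V_\ell$. Split it into paths at the vertices of $V_\ell$ and at its branching vertices. These paths are the *segments of level $\ell$*. Segments of level 0 are single edges. A level-$\ell$ segment either lies in a unique level-$(\ell+1)$ segment, its *parent*, or is edge-disjoint from $T_{\ell+1}$. In the latter case its parent is $\bot$.

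**Lemma 8.** W.h.p., at all times and at every level:

1. Each segment has $O(\log n)$ children.
2. A tree path shares edges with $O(\log n)$ segments whose parent is $\bot$.
3. A tree path shares edges with at most two segments that it does not contain.

*Proof.* Fix a path and condition on $V_\ell$. Project each vertex of $V_\ell$ to its nearest vertex on the path. Every junction between consecutive level-$\ell$ segments along the path receives a projection. If there are at least $c\log n$ junctions, for a large constant $c$, then w.h.p. at least two receive projections from $V_{\ell+1}$. Take a union bound over paths, levels and times.

The interior of a level-$(\ell+1)$ segment receives no projection from $V_{\ell+1}$, which proves (1). A path meets $T_\ell$ and $T_{\ell+1}$ in nested subpaths. So the segments in (2) form at most two runs, and at most one vertex of each run receives such a projection. This proves (2). The segments in (3) can occur only at the two ends of the path's intersection with $T_\ell$. ∎

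An edge lies in $T_\ell$ exactly when it has vertices of $V_\ell$ on both sides. Along a path between two such vertices, its segment is the maximal run of edges with the same side counts. Thus Tool 3 and binary search find any segment in $\tilde O(1)$ time.

Apply the same definitions to each tree of a forest. At one level, cutting an edge removes at most one segment and merges at most two pairs of segments. A link does the reverse. So a link or cut creates, destroys or changes the parent of $\tilde O(1)$ segments. They lie where the changed edge attaches to the trees $T_\ell$, and are found in $\tilde O(1)$ time by the same searches.

From now on, ignore segments without soft edges. Regard every other segment as its sequence of soft edges, keeping segments of different levels distinct. Let $a(X)$ be the first edge of $X$, in an orientation fixed when $X$ is created, and let $a(\bot)=\bot$.

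A chord *covers* $X$ if its route contains all of $X$. It *splits* $X$ if its route contains some but not all of $X$. Define $\mathrm{near}(p)$ to consist of

- the children of all segments split by $p$, and
- the segments with parent $\bot$ that meet the route of $p$.

By Lemma 8 this set has size $O(\log^2n)$ and can be found in $\tilde O(1)$ time. It contains every segment that $p$ splits and every maximal segment that $p$ covers. Directly from the definition,
$$X\notin\mathrm{near}(p)\ \Longrightarrow\ x_e(p)=x_{a(\mathrm{parent}\,X)}(p)\ \text{ for all }e\in X. \tag{3}$$

### 5.3 Comparing candidates

Let $\sigma_X=x_{a(X)}-x_{a(\mathrm{parent}\,X)}$. Then $x_e=\sum_{X\ni e}\sigma_X$, a sum of $O(\log n)$ terms. By (3), $\sigma_X(p)\ne0$ only if $X\in\mathrm{near}(p)$.

Maintain a dictionary of the nonzero inner products $\langle\sigma_X,\sigma_Y\rangle$. A chord update changes $\tilde O(1)$ of them. The size $\|x_e-x_f\|^2$ of any candidate's cut is then available in $\tilde O(1)$ time.

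To break ties, give each chord a random $\Theta(\log n)$-bit fingerprint. For each $X$ and each dyadic interval of labels, store the XOR of the fingerprints of the chords in $\mathrm{supp}\,\sigma_X$ with labels in that interval. Only nonzero values are stored. This also costs $\tilde O(1)$ per chord update.

The symmetric difference of two candidates' cuts is a symmetric difference of $O(\log n)$ such supports. Descending through the dyadic intervals finds its first chord, or shows that it is empty. A path query tells which cut contains that chord.

The chord sets that occur do not depend on the fingerprints, and there are polynomially many possible tests. So w.h.p. every comparison under $\prec$ is correct. Each takes $\tilde O(1)$ time.

### 5.4 Matches

For each segment keep an edge minimizing $\mathrm{val}(e,\bot)$, computed from its children. A chord update requires recomputation only at the segments it splits. An interval of a segment is a union of $O(\log^2n)$ segments, so we can minimize $\mathrm{val}(e,\bot)$ over it in $\tilde O(1)$ time.

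When a chord is inserted, make it a *guide* with probability $\min\{1,c_0\log n/k\}$. W.h.p., at all times:

- each $C(e)$ contains $n^{o(1)}$ guides;
- for each relevant candidate with $f\ne\bot$, the set $C(e)\cap C(f)$ contains a guide.

The following pairs are *matches*:

1. $\{X,\bot\}$, for each level-0 segment $X$;
2. two distinct children of one segment;
3. two distinct maximal segments covered by one guide.

A match that arises in several ways is stored once, with a reference count. The candidates of a match take one element from each member.

Every relevant candidate belongs to a match. If $f=\bot$, use type 1. Otherwise take a guide containing $e$ and $f$. If they lie in different maximal covered segments, use type 3. If they lie in the same one, use type 2 at the lowest segment containing both.

Each match maintains its best candidate, its *winner*. Type 1 is trivial. In the other types, $X$ and $Y$ are disjoint stretches of one tree path. Number their edges $e_1,e_2,\dots$ and $f_1,f_2,\dots$, moving away from the other segment. Put
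$$M_{ij}=\mathrm{val}(e_i,f_j)=\mathrm{val}(e_i,\bot)+\mathrm{val}(f_j,\bot)-2\sum_p w(p)\,x_{e_i}(p)\,x_{f_j}(p). \tag{4}$$
A route that meets both segments contains a prefix of each. Hence each nonzero term $-2w(p)x_{e_i}(p)x_{f_j}(p)$ is a negative constant on a top-left rectangle and zero elsewhere. So $M$ is Monge, as observed in [MN20].

Apply Lemma 6 as follows.

- When the match is created, list $C(e_1)\cap C(f_1)$ and announce the ends of these chords' prefixes.
- When an updated chord splits $X$ or $Y$, announce the at most four ends of its row and column intervals.
- Any other chord update adds one constant to all of $M$ and is ignored.

On a rectangle crossed by no announced line, the last sum in (4) is constant. Two interval minimizations therefore provide the base oracle. Creating a match costs $\tilde O(\Lambda)$, and updating it costs $n^{o(1)}$ amortized.

### 5.5 A tournament among the matches

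One chord update can change the values of many winners. We group the matches so that few comparisons change.

Give $\bot$ level $\infty$. For a pair $\{X,Y\}$, possibly with $X=Y$, define its *parent pair* by replacing the member of lower level by its parent. If the levels are equal, replace both. The matches and all their ancestor pairs form a tree of depth $O(\log n)$ with root $\{\bot,\bot\}$. Call its vertices *nodes*.

Each node keeps, in a balanced search tree, the winners of its children and the winner of its own match if it is one. The best of these is the node's winner. The root's winner is the output of Proposition 7.

**Lemma 9.** Each segment $X$ is a member of $n^{o(1)}$ nodes.

*Proof.* Matches of types 1 and 2 and their ancestors contribute only $\{X,\bot\}$, $\{X,X\}$ and $O(\log n)$ sibling pairs. Each guide contributes $\tilde O(1)$ nodes in total. It suffices to show that a guide contributing $\{X,Y\}$, with $Y\notin\{X,\bot\}$, contains the first or last edge of $X$.

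Suppose this node is reached from the guide's match $\{X_0,Y_0\}$, with $X$ reached from $X_0$ and $Y$ from $Y_0$. If $X=X_0$, the guide covers $X$.

Otherwise the replacement rule gives $\ell:=\mathrm{level}(X)\le\mathrm{level}(Y)$. If also $Y\ne Y_0$, the levels are equal, so $X$ and $Y$ are disjoint. If $Y=Y_0$, then $X\not\subseteq Y$ because $X_0$ is disjoint from $Y_0$, so again they are disjoint. Both lie in $T_\ell$, and the guide meets both. Its path therefore leaves $X$ through an end, and contains the first or last soft edge of $X$. ∎

**Updating a chord $p$.** Call a node *touched* if it or one of its descendants has a member in $\mathrm{near}(p)$. There are $n^{o(1)}$ touched nodes, by Lemma 9.

Consider an untouched child of a node $\{X,Y\}$, and a candidate $\{e,f\}$ of any match in that child's subtree. Applying (3) along the path from the match to $\{X,Y\}$ gives
$$|x_e(p)-x_f(p)|=|x_{a(X)}(p)-x_{a(Y)}(p)|.$$
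So all candidates below the untouched children of $\{X,Y\}$ change in value by the same amount. The winners of those children, and their relative order, remain valid.

We therefore remove from the search trees the entries contributed by touched nodes and their matches. We then update the comparison tables, the segment minima and the affected matches. Finally we reinsert the entries bottom-up. This takes $n^{o(1)}$ amortized time.

If $p$ is a guide, we also create or release its $\tilde O(1)$ matches and their ancestor nodes, at cost $k\,n^{o(1)}$. W.h.p. there are $\tilde O(m/k+1)$ such guide updates.

### 5.6 Changing the tree

Suppose a batch removes or adds $\rho$ tree edges. A change of label counts as a removal and an addition. Call a segment *dirty* if the batch creates it, destroys it or changes its parent. There are $\tilde O(\rho)$ dirty segments.

In each component of the forest of unchanged edges, take the minimal subtree containing the endpoints of changed edges. Let $\Sigma$ be the union of these subtrees. Split $\Sigma$ at those endpoints and at its branching vertices into $O(\rho)$ paths, called *strands*. Mark

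- every changed soft edge;
- the first and last soft edge of each strand;
- $a(X)$ and $a(\mathrm{parent}\,X)$ for each dirty $X$, in the old and the new tree.

Let $Z$ be the set of chords whose old or new route contains a marked edge. Then $|Z|=\tilde O(\rho\Lambda)$, and $Z$ contains $\rho\,n^{o(1)}$ guides. Section 5.1, applied to both trees, lists $Z$ in $\tilde O(\rho\Lambda)$ time.

**Claim.** A chord outside $Z$ has the same route, as a sequence, in both trees.

*Proof.* If either of its two tree paths uses only unchanged edges, the paths coincide. Otherwise each path runs from one endpoint to the nearest vertex of $\Sigma$, continues along strands and changed edges, and finally runs from $\Sigma$ to the other endpoint. The first and last portions are the same in both trees. The middle portion reaches an end of every strand that it uses. If it contained a soft edge, it would therefore contain a marked edge. ∎

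Temporarily delete $Z$ from the structures of Sections 5.3–5.5, using ordinary chord updates. For every remaining chord $p$, the value $\sigma_X(p)$ is zero for dirty $X$ in both trees, and is unchanged for other $X$. The comparison tables are thus already correct for the new tree.

A remaining guide covers no dirty segment, so it keeps the same matches. By the Claim, each match without a dirty member keeps its numbering and its matrix.

Compute the minima of the new segments. Replace the matches of types 1 and 2 that have dirty members. Detach every node with a dirty member from its parent, and repeatedly discard nodes that have neither a match nor a child. Attach the surviving detached nodes and the new matches to their new parent pairs, creating ancestors as needed. Recompute the winners along the old and new ancestor paths.

Nodes without dirty members keep their parent pairs. By Lemma 9, only $\rho\,n^{o(1)}$ nodes are involved. Finally reinsert $Z$, keeping each chord's label and random choices.

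The batch costs $\rho k\,n^{o(1)}$ in total. To initialize, build the structures for $T$ in time $nk\,n^{o(1)}$ and insert the initial chords. This proves Proposition 7. ∎

## 6. Proof of Theorem 1

First assume that the update sequence is fixed in advance. Tool 1 answers all queries while $G$ is disconnected.

For each power of two $k$, start the following structure the first time $G$ has at least $nk/2$ edges, and keep it running thereafter. It is running whenever $\lambda\ge k$. Every started value satisfies $nk\le2m$, so there are $O(\log n)$ of them.

**Tree packing.** We follow [Kar00, TK00]. Let $H$ contain each edge of $G$ independently with probability $q=\min\{1,c_0\log n/k\}$. Maintain $\tau=\Theta(\log^2n)$ forests $P_1,\dots,P_\tau$. Here $P_i$ is the minimum spanning forest of $H$ under the *loads*, where the load of an edge is the number of earlier forests containing it. Ties are broken by the edge order. Complete each forest to a tree using a fixed Hamiltonian path of dummy edges of infinite weight.

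Inserting an edge into $H$ never increases another edge's load after $i$ rounds. This follows by induction. If an edge has its old load before a round and is selected in the new packing, it was also selected in the old one, where its competitors were fewer and no lighter. The total decrease in load is at most $i$, since the new edge has load at most $i$. Deletion is the reverse operation. By Tool 1, an update of $H$ therefore costs $\tilde O(1)$ amortized time and changes $\tilde O(1)$ tree edges.

Suppose $k\le\lambda<2k$, and let $c$ be the edge connectivity of $H$. By Tool 4, w.h.p. $1\le c=O(\log n)$ and the canonical cut has at most $1.25c$ edges in $H$.

By the Nash-Williams–Tutte theorem, $H$ with every edge doubled has $c$ disjoint spanning trees. So under the weights $y=1.1^{\mathrm{load}}$, each chosen tree has weight at most $(2/c)\,y(E(H))$. Each round thus multiplies $y(E(H))$ by at most $1+0.2/c$. For a large enough constant in $\tau$, every final load is at most
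$$\frac{0.2\tau/c+\ln|E(H)|}{\ln1.1}\le\frac{2.2\tau}{c}.$$
The trees cross the canonical cut at most $2.75$ times on average. Hence some $P_i$ crosses it at most twice.

**Bounding congestion.** Take $\Theta(\log n)$ further independent samples $R_j$ of $G$, each at rate $1/(4k)$. For each pair $(i,j)$, apply Proposition 3 to the multigraph $K=P_i+R_j$. Feed it insertions before deletions, so that it stays connected. Let $T_{ij}$ be the resulting tree, and set $\Lambda=\Theta(k\alpha\log n)$.

At a fixed time, at most $n^\alpha$ cuts cross $P_i$ in at most $\alpha$ edges. This family is independent of $R_j$. By a Chernoff bound, a cut with at least $\Lambda$ edges of $G$ has at most $\alpha$ edges of $R_j$ with probability at most $e^{-\Lambda/(32k)}$. A union bound and Proposition 3(b) show that w.h.p. every soft edge of $T_{ij}$ always has $|C(e)|\le\Lambda-1$. This holds whatever the current value of $\lambda$.

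Run Proposition 7 on each pair $(G,T_{ij})$, with randomness independent of $H$ and the $R_j$. Give it each update of $G$ first, and then the resulting batch of tree changes. The bound $\Lambda$ holds between these two steps as well. Use the same labels and fingerprints in all instances, so that Section 5.3 can also compare their winners.

**Correctness.** Let $k\le\lambda<2k$. Each $R_j$ misses the canonical cut with probability at least $1-\lambda/(4k)\ge1/2$. So w.h.p. there is a pair $(i,j)$ for which this cut has at most two edges of $K$. By Proposition 3(a), it crosses $T_{ij}$ in one or two edges, all soft. If there are two, say $e$ and $f$, then
$$2|C(e)\cap C(f)|=|C(e)|+|C(f)|-\lambda\ge\lambda\ge k.$$
Thus the canonical cut is the cut of a relevant candidate.

Every winner is a cut of $G$. The least size of a winner is therefore $\lambda$, and the best winner at the scale $k\le\lambda<2k$ is the canonical cut. It separates two vertices exactly when their tree path contains an odd number of its tree edges. Section 5.1 lists its edges in $k\,n^{o(1)}$ time, and we output them in sorted order.

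**Time.** W.h.p. the samples at scale $k$ receive $\tilde O(m/k+1)$ initial edges and updates. By Proposition 3, each $T_{ij}$ undergoes $r=(n+m/k)\,n^{o(1)}$ changes. Proposition 7 then costs $(m+kn)\,n^{o(1)}=m\,n^{o(1)}$. There are polylogarithmically many instances.

**Adaptive adversaries.** Fix the adversary's random bits. Consider the ideal interaction in which every answer is the canonical one. It defines a single update sequence, which does not depend on our random bits. W.h.p. the algorithm is correct and within its time bound on that sequence. On this event, induction over the operations shows that the real interaction is the ideal one. This is the robustness argument of [K26], and it completes the proof. ∎

## 7. Proof of Theorem 2

**Maximal subgraphs.** We implement repeated cut removal with a dynamic minimum cut structure, as in [GIKP22].

Repeatedly remove vertices of degree less than $k$, outputting each as a singleton. The remaining $n'$ vertices satisfy $n'k\le2m$. If $m\ge n'^4$, merge parallel edges into weighted edges and recursively apply a cubic-time minimum cut algorithm. This takes $\tilde O(m)$ time.

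Otherwise add a hub, joined by $k$ parallel edges to one vertex of each component, and apply Theorem 1. The augmented graph is $k$-edge-connected exactly when every component is.

While its minimum cut has fewer than $k$ edges, list the canonical cut. It contains no hub edge, and both its sides are connected. It therefore splits one component into exactly two. Find an endpoint of a cut edge on the side away from the hub, join it to the hub by $k$ edges, and delete the cut edges.

No such cut can split a $k$-edge-connected subgraph. The final components are thus exactly the maximal ones. There are $O(m+n'k)=O(m)$ updates. They depend on the reported cuts, which Theorem 1 allows. The total time is $O(n)+m^{1+o(1)}$.

**Strengths.** Suppose all strengths lie in an integer interval $[a,b]$ with $a<b$, initially $[1,m]$. Compute the partition for $k=\lceil(a+b)/2\rceil$.

An edge inside a class has strength at least $k$, and has the same strength in the subgraph induced by that class. Every other edge has strength below $k$, and has the same strength after all classes are contracted. Indeed, contraction does not lower connectivity, while a $k'$-edge-connected subgraph of the quotient expands to a $\min\{k,k'\}$-edge-connected subgraph.

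Recurse on the classes with $[k,b]$ and on the quotient with $[a,k-1]$, dropping isolated vertices. Each edge enters one subproblem in each of $O(\log m)$ rounds. Repeat each call $O(\log m)$ times with a time cutoff and take the majority answer, so that small subproblems also succeed with probability $1-1/\mathrm{poly}(m)$. The total time is $O(n)+m^{1+o(1)}$. ∎

## References

- [AHLT05] S. Alstrup, J. Holm, K. de Lichtenberg, M. Thorup. Maintaining information in fully dynamic trees with top trees. *ACM Trans. Algorithms*, 2005.
- [C+21] P. Chalermsook et al. Vertex sparsification for edge connectivity. SODA 2021.
- [Din92] Y. Dinitz. The 3-edge-components and a structural description of all 3-edge-cuts in a graph. WG 1992.
- [dVC25] T. de Vos, A. Christiansen. Tree-packing revisited: faster fully dynamic min-cut and arboricity. SODA 2025.
- [EHL25] A. El-Hayek, M. Henzinger, J. Li. Fully dynamic approximate minimum cut in subpolynomial time per operation. SODA 2025.
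- [EHL26] A. El-Hayek, M. Henzinger, J. Li. Deterministic and exact fully-dynamic minimum cut of superpolylogarithmic size in subpolynomial time. arXiv:2512.13105.
- [F+20] S. Forster, D. Nanongkai, L. Yang, T. Saranurak, S. Yingchareonthawornchai. Computing and testing small connectivity in near-linear time and queries via fast local cut algorithms. SODA 2020.
- [G+23] G. Goranci, M. Henzinger, D. Nanongkai, T. Saranurak, M. Thorup, C. Wulff-Nilsen. Fully dynamic exact edge connectivity in sublinear time. SODA 2023.
- [GHT18] G. Goranci, M. Henzinger, M. Thorup. Incremental exact min-cut in polylogarithmic amortized update time. *ACM Trans. Algorithms*, 2018.
- [GIKP22] L. Georgiadis, G. Italiano, E. Kosinas, D. Pattanayak. On maximal k-edge-connected subgraphs of undirected graphs. arXiv:2211.06521.
- [HK99] M. Henzinger, V. King. Randomized fully dynamic graph algorithms with polylogarithmic time per operation. *J. ACM*, 1999.
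- [HKMR25] M. Henzinger, E. Kosinas, R. Münk, H. Räcke. Efficient contractions of dynamic graphs – with applications. arXiv:2509.05157.
- [HLT01] J. Holm, K. de Lichtenberg, M. Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. *J. ACM*, 2001.
- [JS21] W. Jin, X. Sun. Fully dynamic s-t edge connectivity in subpolynomial time. FOCS 2021.
- [JST24] W. Jin, X. Sun, M. Thorup. Fully dynamic min-cut of superconstant size in subpolynomial time. SODA 2024; arXiv:2401.09700.
- [K26] Y. Kenneth-Mordoch. Faster pseudo-deterministic minimum cut. arXiv:2602.14550.
- [Kar99] D. Karger. Random sampling in cut, flow, and network design problems. *Math. Oper. Res.*, 1999.
- [Kar00] D. Karger. Minimum cuts in near-linear time. *J. ACM*, 2000.
- [KK26] Y. Kenneth-Mordoch, R. Krauthgamer. Fully dynamic edge connectivity in $\tilde O(n^{12/13})$ time. arXiv:2607.10689.
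- [KKM13] B. Kapron, V. King, B. Mountjoy. Dynamic graph connectivity in polylogarithmic worst case time. SODA 2013.
- [KMNS12] H. Kaplan, S. Mozes, Y. Nussbaum, M. Sharir. Submatrix maximum queries in Monge matrices and Monge partial matrices, and their applications. SODA 2012.
- [MN20] S. Mukhopadhyay, D. Nanongkai. Weighted min-cut: sequential, cut-query, and streaming algorithms. STOC 2020.
- [NS23] C. Nalam, T. Saranurak. Maximal k-edge-connected subgraphs in weighted graphs via local random contraction. SODA 2023.
- [SY23] T. Saranurak, W. Yuan. Maximal k-edge-connected subgraphs in almost-linear time for small k. ESA 2023.
- [Tho07] M. Thorup. Fully-dynamic min-cut. *Combinatorica*, 2007.
- [TK00] M. Thorup, D. Karger. Dynamic graph algorithms with applications. SWAT 2000.
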